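\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,natbib,enumitem}
\usepackage[most]{tcolorbox}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{A\arabic{lemma}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\ACC}{\mathsf{ACC}^0}
\newcommand{\SYM}{\mathsf{SYM}}

\begin{document}

\title{Computing Quadratic Characters and Threshold Circuits\\ in the Number-on-Forehead Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper constructs a deterministic simultaneous number-on-forehead protocol for sums of products of local functions. If there are $s$ products and each factor depends on at most $d$ foreheads, then $\mathrm{poly}(d,\log s)$ players compute the sum modulo $N$ with $(2d\log s)^{O(\log 2d)}\log N$ bits. The number of factors and the length of the inputs are unrestricted. As a result, two natural families of functions cannot be polynomially hard for polylogarithmically many players. The first consists of constant-depth circuits of size $\mathrm{poly}(n)$ with two layers of symmetric gates and arbitrary $\ACC$ circuits between and below them. The second is the quadratic character of $x_1+\dots+x_k$ in a field of order $p^n$, for any fixed odd prime $p$. Both are computed with $2^{O((\log\log n)^2)}$ bits by $(\log n)^{O(1)}$ players.
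\end{abstract}

\section{Introduction}

In the number-on-forehead model of \citet{CFL83}, $k$ players evaluate a function of $x_1,\dots,x_k$, and player $v$ sees every input except $x_v$. For inputs of $n$ bits, \citet{BNS92} proved lower bounds of the form $n/2^{O(k)}$ for the generalized inner product and for the quadratic character of $x_1+\dots+x_k$. These bounds are empty once $k$ exceeds $\log n$. Finding a function in $\mathsf{P}$ which remains hard for polylogarithmically many players is known as breaking the \textit{$\log n$ barrier}. A prior question is where such a function can be found. For the generalized inner product, the decay of the lower bound is real, because the function becomes easy \citep{Grolmusz94}. For character sums, it has remained unclear whether the decay comes from the function or from the proof. In terms of circuits, a single symmetric gate on top of $\ACC$ is known to be easy. For a second layer of symmetric gates, protocols were available only in special cases.

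This paper shows that a second layer of symmetric gates does not give polynomial hardness, and neither do character sums in small characteristic. Take any constant-depth circuit of size $S$ and of the form $\SYM\circ\ACC\circ\SYM\circ\ACC$. Under every partition of its inputs, $(\log S)^{O(1)}$ players evaluate it with $2^{O((\log\log S)^2)}$ bits. Now fix an odd prime $p$. The quadratic character of $x_1+\dots+x_k$ in $\F_{p^n}$ is computed by $O(\log^{14}n)$ players with $2^{O((\log\log n)^2)}$ bits. The same holds for every coordinate of every power of the sum. All of these protocols are deterministic and simultaneous: each player sends one message to a referee who sees no input.

Both results follow from a protocol for sums of $s$ products whose factors depend on at most $d$ foreheads each. One such product is easy to compute. The difficulty is to add $s$ of them at a cost far below $s$. The protocol splits the $j$-th product into two parts $P_jL_j$ and writes:
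\begin{equation}\label{eq:identity}
\sum_j P_jL_j=\Big(\sum_j P_j\Big)\Big(\sum_j L_j\Big)-\sum_{i\neq j}P_iL_j.
\end{equation}
The split is different for each $j$. It is chosen so that every product on the right has its \textit{degree} halved on some group of players, where the degree is the largest number of foreheads in the group on which a factor depends. After about $\log d$ rounds, each product is visible to some player. Applied directly, this recursion needs quasi-polynomially many players. Running it on overlapping committees instead brings the number down to a polynomial.

Two limitations should be stated at the outset. The cost is quasi-polylogarithmic, so lower bounds between $(\log n)^{\omega(1)}$ and $2^{O((\log\log n)^2)}$ remain possible for these functions. Also, the result for characters requires small characteristic. The Legendre symbol modulo an $n$-bit prime is not covered.

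\subsection*{Structure of the Paper}
Section \ref{sec:setting} defines the class of functions, outlines the protocol and states the halving recursion. Section \ref{sec:degree} uses few players to reduce the degree to zero, and Section \ref{sec:protocol} gives the resulting protocol. Sections \ref{sec:circuits} and \ref{sec:fields} apply it to circuits and to finite fields. Appendix \ref{apx:prelim} collects four elementary lemmas, and Appendix \ref{apx:proofs} proves the main results.

\subsection*{Related Literature}
Three lines of work are relevant: lower bounds and candidates for the barrier, protocols derived from circuits, and protocols for composed functions.

The lower bound of \citet{BNS92} for the quadratic character modulo an $n$-bit prime is $\Omega(n/2^k)$. It rests on Weil's estimate, and \citet{BHK01} extend the argument to other finite fields and characters. The prime-field function is among the candidates for the barrier discussed by \citet{BGKL03}. Other candidates are products of matrices \citep{Raz00} and interleaved products in groups \citep{GV19}. The results below do not apply to these two.

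\citet{HG91} observed that $d+1$ players can evaluate a symmetric function of ANDs of fan-in $d$, because each AND is visible to some player. By the depth reduction of \citet{Yao90} and \citet{BT94}, this covers $\SYM\circ\ACC$ with polylogarithmically many players. Section \ref{sec:circuits} uses the same depth reduction. The visibility argument itself fails for a second symmetric layer, since each gate in that layer can depend on all foreheads.

The closest results are protocols for a symmetric function of $s$ inner functions, where each player contributes $t$ bits to each inner function. For $t=1$, these are due to \citet{Grolmusz94}, \citet{BGKL03} and \citet{ACFN15}. \citet{CS14} handle arbitrary inner functions with about $2^t\log s$ players, which is polylogarithmic for $t=O(\log\log s)$. \citet{Hamoudi18} gives a deterministic simultaneous protocol for constant $t$ and symmetric inner functions. Here the inner functions must have some structure, but $t$ is unrestricted and the players' bits may interact through further layers of gates. \citet{BPP26} recently obtained quasi-polynomial \textit{private} simultaneous protocols for all functions. Their messages are longer than the inputs, and their result is not used here.

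Several ingredients are classical. Multiplying two aggregates and subtracting the cross terms, as in (\ref{eq:identity}), is familiar from fast matrix multiplication \citep{Pan80}. The committees are constructed by a standard probabilistic argument, and play a role similar to the designs of \citet{NW94}. The last step combines random colorings, as in \citet{AYZ95}, with Newton's identities in several sets of variables \citep{MacMahon16}. Section \ref{sec:fields} uses the known parallel algorithms for powering, which rely on Frobenius maps, Chinese remaindering and discrete logarithms \citep{BCH86,FT88,HV06}, together with modulus-amplifying polynomials \citep{Toda91,BT94}.

\subsection*{Notation}
Logarithms are in base $2$, and $[k]=\{1,\dots,k\}$. The input is $x=(x_1,\dots,x_k)\in X=X_1\times\dots\times X_k$, where the sets $X_v$ are finite. For a function $z$ on $X$, $\dep(z)$ is the set of $v\in[k]$ such that changing $x_v$ alone can change $z(x)$. The function $z$ is \textit{visible} to player $v$ if $v\notin\dep(z)$. It is a \textit{$d$-junta} if $|\dep(z)|\leq d$. A function $F$ is an \textit{integer polynomial in} $G_1,\dots,G_M$ if $F=\Phi(G_1,\dots,G_M)$ on $X$, for a polynomial $\Phi$ with integer coefficients that do not depend on $x$.

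\section{Setting and Assumptions}\label{sec:setting}

In a \textit{simultaneous protocol}, each player $v$ sends the referee a message that depends only on $(x_w)_{w\neq v}$. The referee must determine the output from the messages, for every $x\in X$. The cost is the total length of the messages. There is no randomness and no restriction on local computation. An upper bound in this model also holds when the players can interact or use randomness.

\begin{definition}[Sums of Products]
For a collection $\cZ$ of integer-valued functions on $X$, $\Sigma_s(\cZ)$ is the set of functions that are sums of at most $s$ finite products of members of $\cZ$. The empty product is $1$. For $W\subseteq[k]$, $\cJ(W,d)$ is the collection of all $z:X\to\Z$ with $|\dep(z)\cap W|\leq d$.
\end{definition}

\begin{assumption}[Local Factors]\label{ass:local}
$F\in\Sigma_{2^\lambda}(\cJ([k],d))$ for some integers $d\geq1$ and $\lambda\geq1$.
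\end{assumption}

Assumption \ref{ass:local} bounds the number of products by $s=2^\lambda$, but does not bound the number of factors in a product. Typically, each product depends on all $k$ foreheads. Any $d+1$ players can compute one product modulo $N$, by sharing out its factors according to who sees them. Repeating this for each product costs about $s(d+1)\log N$ bits, which is exponential in $\lambda$.

\subsection{Outline of the Protocol}
The first three steps below rewrite $F$. They are carried out before the input is known, and only the last step involves communication.

\begin{tcolorbox}[colback=white,sharp corners]
\textbf{Computing $F(x)$ modulo $N$:}
{\small
\begin{enumerate}[itemsep=1pt,topsep=3pt]
\item \textbf{From degree $d$ to degree $O(\log d)$}
\begin{enumerate}[itemsep=0pt,topsep=0pt]
\item[i.] Fix many overlapping committees of players.
\item[ii.] Mark each factor with the committees in which it depends on many foreheads.
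\item[iii.] Apply (\ref{eq:identity}) recursively, until each sum has a committee that marks none of its factors.
\end{enumerate}
\item \textbf{From degree $O(\log d)$ to degree $O(\log\log d)$}\\
Repeat Step 1 for each sum, inside its committee.
\item \textbf{From degree $O(\log\log d)$ to degree $0$}\\
Use Newton's identities to express each remaining sum through functions that are each visible to some player.
\item \textbf{Communication}\\
The players send residues of these functions. The referee evaluates the polynomials found in Steps 3, 2 and 1, in that order.
\end{enumerate}}
\end{tcolorbox}

\subsection{Halving the Degree}

\paragraph{An example with pairwise factors.} Consider a sum over labels $j\in\{0,1\}^\lambda$:
\[ F(x)=\sum_{j}\prod_{v<w}z_{j,vw}(x_v,x_w). \]
Divide the players into $2\lambda$ groups $V_{a,\beta}$, one for each position $a\in[\lambda]$ and bit $\beta\in\{0,1\}$. The label $j$ selects half of the groups, namely $S_j=\bigcup_aV_{a,j_a}$. Let $P_j$ be the product of the factors $z_{j,vw}$ with both $v$ and $w$ in $S_j$, and let $L_j$ be the product of the others.

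Take a cross term $P_iL_j$ in (\ref{eq:identity}), and let $a$ be the first position where $i$ and $j$ differ. The group $V_{a,j_a}$ lies inside $S_j$ and outside $S_i$. Hence $P_i$ does not depend on this group, and each factor of $L_j$ depends on at most one of its members. The degree on this group has dropped from $2$ to $1$. There are almost $s^2$ cross terms, but they fall into only $2\lambda$ sums, one for each group.

The same step can now be repeated inside each group, with labels of $2\lambda$ bits. The degree then drops to $0$. In total, $2\lambda\times4\lambda$ players suffice.

\paragraph{The general recursion.} The argument uses only the fact that each factor has a small set attached to it. That set need not be a set of players. It will be useful to state the result for an abstract set of \textit{marks}. For integers $\lambda\geq1$ and $r\geq0$, let:
\[ B(\lambda,r)=\prod_{i=1}^r(2^i\lambda)\leq(2^r\lambda)^r. \]

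\begin{proposition}[Removing a Mark]\label{prop:marks}
Let $V$ be a set of size $B(\lambda,r)$. Suppose each $z\in\cZ$ is given a set $\mu(z)\subseteq V$ with $|\mu(z)|<2^r$, and let $\cZ_v=\{z\in\cZ:v\notin\mu(z)\}$. Then every $F\in\Sigma_{2^\lambda}(\cZ)$ is an integer polynomial in at most $3^rB(\lambda,r)$ functions, each of which belongs to $\Sigma_{2^{2^r\lambda}}(\cZ_v)$ for some $v\in V$.
\end{proposition}

If $V$ is a set of players and $\mu(z)=\dep(z)\cap V$, then each of these functions is visible to some player. This already gives a protocol, with $(2d\lambda)^{O(\log2d)}$ players. The next section reduces the number of players to a polynomial in $d$ and $\lambda$.

\section{Reducing the Degree with Few Players}\label{sec:degree}

\subsection{Large Degrees}
Proposition \ref{prop:marks} needs many marks. A small set of players has many subsets, so committees can serve as marks. A factor is marked by a committee if it depends on many of its members. For random committees, Lemma \ref{lem:committees} shows that no set of $d$ players has a large intersection with $d$ different committees. Each factor therefore has fewer than $d$ marks, and Proposition \ref{prop:marks} applies.

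\begin{proposition}[Logarithmic Degree on Committees]\label{prop:large}
Let $d,\lambda\geq1$ and $u\geq\max(d^2,2d\lambda)$ be integers, and let $r=\lfloor\log d\rfloor+1$. Suppose $W\subseteq[k]$ has $u^2$ elements. Then every $F\in\Sigma_{2^\lambda}(\cJ(W,d))$ is an integer polynomial in at most $(6d\lambda)^r$ functions, each of which belongs to
\[ \Sigma_{2^{2d\lambda}}\big(\cJ(U,2r+4)\big) \]
for some $U\subseteq W$ with $|U|=u$.
\end{proposition}

The degree falls from $d$ to $O(\log2d)$. In exchange, the number of available players is replaced by its square root, and $\lambda$ is multiplied by $2d$.

\subsection{Small Degrees}
Proposition \ref{prop:large} never reaches degree $0$. The last step splits each product into $d+1$ parts at once. The number of players it needs grows faster than exponentially in $d$, but only linearly in $\lambda$.

\begin{proposition}[From Small Degree to Visibility]\label{prop:small}
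Let $d,\lambda\geq1$ be integers and $m=d+1$. Suppose $U\subseteq[k]$ has $2m^{m+1}\lambda$ elements and $F\in\Sigma_{2^\lambda}(\cJ(U,d))$. Then $d!\,F$ is an integer polynomial in at most $2^m|U|$ integer-valued functions, each of which is visible to some player in $U$.
\end{proposition}

\section{Properties of the Protocol}\label{sec:protocol}

After two applications of Proposition \ref{prop:large}, the degree is of order $\log\log d$. The factor $m^{m+1}$ in Proposition \ref{prop:small} is then $d^{o(1)}$. This yields the main result.

\begin{theorem}[Sums of Products of Juntas]\label{th:main}
There is an absolute constant $C$ with the following property. Suppose Assumption \ref{ass:local} holds and $k\geq Cd^5\lambda^4$. Then, for every integer $N\geq2$, $F\bmod N$ has a simultaneous protocol of cost at most:
\[ (2d\lambda)^{C\log(2d)}\log N. \]
\end{theorem}

The cost does not depend on $k$ or on the sets $X_v$. The exponents $5$ and $4$ are not optimized, but some polynomial dependence on $d$ and $\lambda$ is necessary. For $k\leq d$, every function satisfies Assumption \ref{ass:local}. For $d=1$ and $N=2$, the class contains the generalized inner product of length $2^\lambda$, which requires $\Omega(2^\lambda/4^k)$ bits \citep{BNS92}.

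\section{Application to Circuits with Two Symmetric Layers}\label{sec:circuits}

A gate is \textit{symmetric} if its output depends only on the number of its input wires that carry a $1$. Fix a depth $\Delta$ and a modulus $m_0$. A $\SYM\circ\ACC$ circuit is a symmetric gate applied to circuits of depth at most $\Delta$, made of NOT gates and of AND, OR and $\mathrm{MOD}_{m_0}$ gates of unbounded fan-in. The size of a circuit is its number of inputs, gates and wires.

\begin{assumption}[Two Symmetric Layers]\label{ass:circuit}
$f(x)=C_0(C_1(x),\dots,C_t(x))$, where $C_0,\dots,C_t$ are $\SYM\circ\ACC$ circuits of total size at most $S$, with $S\geq4$. The input bits are divided arbitrarily among the $k$ foreheads.
\end{assumption}

The proof uses the following theorem of \citet{BT94}, see also \citet{CP19}. There is a constant $c=c(\Delta,m_0)$ such that every $\SYM\circ\ACC$ circuit of size at most $S$ computes a function of the form:
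\begin{equation}\label{eq:BT}
h(y),\qquad \deg y\leq D,\qquad \|y\|_1\leq2^D,\qquad D=\lceil(\log S)^c\rceil.
\end{equation}
Here $h$ maps $\Z$ to $\{0,1\}$, $y$ is a polynomial in the input bits with integer coefficients, and $\|y\|_1$ is the sum of the absolute values of these coefficients.

The polynomial $y$ is a sum of $D$-juntas, so any exponential of $y$ is a product of $D$-juntas. Over a suitable prime field, $h(y)$ is a short linear combination of such exponentials. This is the link with Assumption \ref{ass:local}.

\begin{theorem}[Two Symmetric Layers]\label{th:circuits}
There is a constant $C=C(\Delta,m_0)$ with the following property. If Assumption \ref{ass:circuit} holds and $k\geq(\log S)^C$, then $f$ has a simultaneous protocol of cost at most $2^{C(\log\log S)^2}$.
\end{theorem}

For circuits of quasi-polynomial size in $n$, this gives $(\log n)^{O(1)}$ players and cost $2^{O((\log\log n)^2)}$. The class contains all depth-three circuits $\mathrm{MAJ}\circ\mathrm{MAJ}\circ\mathrm{AND}$, with no bound on the bottom fan-in. The lower symmetric gates may also be replaced by threshold gates with arbitrary weights. Such a gate is computed by a polynomial-size $\mathsf{AC}^0$ circuit over one layer of symmetric gates \citep{MT98}, and the $\mathsf{AC}^0$ part can be absorbed into $C_0$.

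\section{Application to the Quadratic Character}\label{sec:fields}

Let $q=p^n$ with $p$ prime and $n\geq2$, and let $X_v=\F_q$ for every $v$. For odd $p$, the quadratic character $\chi$ equals $0$ at zero, $1$ at non-zero squares and $-1$ elsewhere. The trivial protocol for $\chi(x_1+\dots+x_k)$ costs $\Theta(n\log p)$ bits. The bounds based on Weil's estimate show that this order is optimal for fixed $k$. Since $\chi(\xi)=\xi^{(q-1)/2}$, the character is a special case of the following result.

\begin{theorem}[Powers and Characters of a Sum]\label{th:fields}
There is an absolute constant $C$ with the following property. Let $e\geq1$ be an integer and let $\tau:\F_q\to\F_p$ be $\F_p$-linear. If $k\geq Cp^5\log^{14}(pn)$, then
\[ \tau\big((x_1+\dots+x_k)^e\big) \]
has a simultaneous protocol of cost at most $2^{C\log^2(p\log n)}$. For odd $p$, the same holds for $\chi(x_1+\dots+x_k)$.
\end{theorem}

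When $p\leq(\log n)^{O(1)}$, the number of players is polylogarithmic and the cost is $2^{O((\log\log n)^2)}$. In particular, there is no lower bound of the form $n^{\varepsilon}/k^{O(1)}$ for the quadratic character over $\F_{3^n}$, for any $\varepsilon>0$. The choice $e=q-2$ gives the same conclusion for the trace of the inverse of the sum. The proof is direct and does not use (\ref{eq:BT}).

\section{Conclusion}\label{sec:conclusion}
This paper shows that polylogarithmically many players can add quasi-polynomially many products of local functions at quasi-polylogarithmic cost. A function that is polynomially hard beyond the $\log n$ barrier must therefore lie outside $\SYM\circ\ACC\circ\SYM\circ\ACC$, and it cannot be the quadratic character of a sum in small characteristic. Three questions remain open. The first is whether the exponent $O(\log2d)$ in Theorem \ref{th:main} can be replaced by a constant. The second is whether a third symmetric layer can be handled. The present argument does not iterate, because the messages it produces are not sums of juntas. The third is the complexity of the quadratic character over prime fields.

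\appendix

\section{Preliminary Results}\label{apx:prelim}

\subsection{Preliminary results for Section \ref{sec:degree}}

\begin{lemma}[Committees]\label{lem:committees}
Let $d,r\geq1$, $u\geq\max(d^2,2)$ and $b\leq u^r$ be positive integers, and let $|W|=u^2$. There are sets $U_1,\dots,U_b\subseteq W$ of size $u$ such that every $E\subseteq W$ with $|E|\leq d$ satisfies $|E\cap U_v|\geq2r+5$ for fewer than $d$ indices $v$.
\end{lemma}

\paragraph{Proof of Lemma \ref{lem:committees}:} It suffices to consider $|E|=d$. Identify $W$ with $[u]\times[u]$, and let the $U_v$ be the graphs of independent uniformly random maps from $[u]$ to $[u]$. Put $t=2r+5$. Any $t$ given points all lie in $U_v$ with probability at most $u^{-t}$. Hence, for fixed $E$ and $v$:
\[ \mathbb{P}(|E\cap U_v|\geq t)\leq d^tu^{-t}\leq u^{-t/2}. \]
There are at most $u^{2d}$ sets $E$, and at most $b^d\leq u^{rd}$ sets of $d$ indices. By independence and the union bound, the conclusion fails with probability at most $u^{2d+rd-td/2}=u^{-d/2}<1$. \qed

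\begin{lemma}[Colorings]\label{lem:colorings}
Let $m\geq2$, $\lambda\geq1$, $|J|\leq2^\lambda$ and $|U|=2m^{m+1}\lambda$. There are maps $\kappa_j:U\to[m]$, $j\in J$, with the following property. For every non-empty $A\subseteq[m]$ and every injective $\iota:A\to J$, some $v\in U$ satisfies $\kappa_{\iota(a)}(v)=a$ for all $a\in A$.
\end{lemma}

\paragraph{Proof of Lemma \ref{lem:colorings}:} Draw all values $\kappa_j(v)$ independently and uniformly. Fix $(A,\iota)$. Since $\iota$ is injective, each $v$ satisfies the condition with probability $m^{-|A|}\geq m^{-m}$, independently across $v$. No $v$ does so with probability at most $\exp(-m^{-m}|U|)=\exp(-2m\lambda)$. There are at most $(|J|+1)^m\leq2^{2m\lambda}$ pairs $(A,\iota)$, so the total failure probability is less than $1$. \qed

\begin{lemma}[Newton's Identity]\label{lem:newton}
Let $J$ be finite, and let $\phi_{j,a}$ be integers for $j\in J$ and $a\in[m]$. For non-empty $A\subseteq[m]$, let $D_A=\sum_\iota\prod_{a\in A}\phi_{\iota(a),a}$, where $\iota$ ranges over the injective maps from $A$ to $J$. Then:
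\[ (m-1)!\sum_{j\in J}\prod_{a=1}^m\phi_{j,a}=\sum_\pi(-1)^{m-|\pi|}(|\pi|-1)!\prod_{A\in\pi}D_A, \]
where $\pi$ ranges over the partitions of $[m]$ and $|\pi|$ is the number of blocks.
\end{lemma}

\paragraph{Proof of Lemma \ref{lem:newton}:} In the ring $\mathbb{Q}[y_1,\dots,y_m]/(y_1^2,\dots,y_m^2)$:
\[ \prod_{j\in J}\Big(1+\sum_{a=1}^m\phi_{j,a}y_a\Big)=1+\sum_{A\neq\emptyset}D_A\prod_{a\in A}y_a. \]
Apply the formal logarithm $1+w\mapsto\sum_{i\geq1}(-1)^{i-1}w^i/i$, which is a finite sum here and turns products into sums. The coefficient of $y_1\cdots y_m$ on the left becomes $(-1)^{m-1}(m-1)!\sum_j\prod_a\phi_{j,a}$. On the right, each partition into $i$ blocks arises $i!$ times in $w^i$, so the coefficient is $\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{A\in\pi}D_A$. \qed

\subsection{Preliminary results for Sections \ref{sec:circuits} and \ref{sec:fields}}

\begin{lemma}[Functions of a Sum of Juntas]\label{lem:exp}
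Let $\ell$ be a prime and let $R$ divide $\ell-1$. Let $y$ be a finite sum of integer-valued $d$-juntas on $X$, and let $h:\Z/R\Z\to\Z$. Then $h(y\bmod R)$ is congruent modulo $\ell$ to a member of $\Sigma_R(\cJ([k],d))$.
\end{lemma}

\paragraph{Proof of Lemma \ref{lem:exp}:} Let $\omega\in\F_\ell^\times$ have order $R$. Interpolation at the $R$ distinct powers of $\omega$ gives $c_0,\dots,c_{R-1}\in\F_\ell$ such that $h(i\bmod R)=\sum_ac_a\omega^{ai}$ in $\F_\ell$ for every $i\in\Z$. Write $y=\sum_ly_l$, where the $y_l$ are integer-valued $d$-juntas. Then, in $\F_\ell$:
\[ h(y(x)\bmod R)=\sum_{a=0}^{R-1}c_a\prod_l\omega^{ay_l(x)}. \]
Each $c_a$ is constant, and each $\omega^{ay_l}$ is a $d$-junta. Replace their values by representatives in $\{0,\dots,\ell-1\}$. \qed

\section{Proofs for the main results}\label{apx:proofs}

\subsection{Proofs for Section \ref{sec:setting}}

\paragraph{Proof of Proposition \ref{prop:marks}:} The proof is by induction on $r$, for all $\lambda$, $\cZ$ and $\mu$ at once. If $r=0$, then $V$ has one element and every $\mu(z)$ is empty, so $F$ itself has the required form.

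Let $r\geq1$. Since $B(\lambda,r)=2\lambda B(2\lambda,r-1)$, the set $V$ can be partitioned into sets $V_{a,\beta}$ of size $B(2\lambda,r-1)$, for $a\in[\lambda]$ and $\beta\in\{0,1\}$. Define:
\[ \cZ^{a,\beta}=\{z\in\cZ:|\mu(z)\cap V_{a,\beta}|<2^{r-1}\}. \]
Write $F=\sum_{j\in J}T_j$, where $J\subseteq\{0,1\}^\lambda$ and each $T_j$ is a product of members of $\cZ$. Put $S_j=\bigcup_aV_{a,j_a}$. Let $L_j$ be the product of those factors $z$ of $T_j$ for which $|\mu(z)\cap S_j|<2^{r-1}$. Let $P_j$ be the product of the remaining factors. These satisfy $|\mu(z)\setminus S_j|<2^r-2^{r-1}=2^{r-1}$. Hence $T_j=P_jL_j$ and, for every $a\in[\lambda]$:
\begin{equation}\label{eq:light}
\text{the factors of $L_j$ lie in $\cZ^{a,j_a}$, and the factors of $P_j$ lie in $\cZ^{a,1-j_a}$.}
\end{equation}

For $\beta\in\{0,1\}$, let $P^{(\beta)}$ and $L^{(\beta)}$ be the sums of $P_j$ and of $L_j$ over the $j\in J$ with $j_1=\beta$. Let $G_{a,\beta}$ be the sum of $P_iL_j$ over the ordered pairs of distinct $i,j\in J$ that first differ at position $a$ and have $j_a=\beta$. Every ordered pair of distinct labels occurs in exactly one $G_{a,\beta}$, so that:
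\begin{equation}\label{eq:step}
F=\big(P^{(0)}+P^{(1)}\big)\big(L^{(0)}+L^{(1)}\big)-\sum_{a,\beta}G_{a,\beta}.
\end{equation}
By (\ref{eq:light}), $P^{(\beta)}\in\Sigma_{2^\lambda}(\cZ^{1,1-\beta})$ and $L^{(\beta)}\in\Sigma_{2^\lambda}(\cZ^{1,\beta})$. A pair $(i,j)$ occurring in $G_{a,\beta}$ has $1-i_a=j_a=\beta$, so (\ref{eq:light}) also gives $G_{a,\beta}\in\Sigma_{2^{2\lambda}}(\cZ^{a,\beta})$.

The right-hand side of (\ref{eq:step}) thus involves $2\lambda+4\leq6\lambda$ functions, each in $\Sigma_{2^{2\lambda}}(\cZ^{a,\beta})$ for some $(a,\beta)$. Apply the induction hypothesis to each of them, with parameters $(2\lambda,r-1)$, collection $\cZ^{a,\beta}$, ground set $V_{a,\beta}$ and marks $\mu(z)\cap V_{a,\beta}$. Each resulting function is a sum of at most $2^{2^{r-1}\cdot2\lambda}=2^{2^r\lambda}$ products, whose factors all lie in $\cZ_v$ for a single $v\in V_{a,\beta}$. The total number of these functions is at most $6\lambda\cdot3^{r-1}B(2\lambda,r-1)=3^rB(\lambda,r)$. Substituting into (\ref{eq:step}) completes the induction. \qed

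\subsection{Proofs for Section \ref{sec:degree}}

\paragraph{Proof of Proposition \ref{prop:large}:} Note that $d<2^r\leq2d$. Let $b=B(\lambda,r)$, so that $b\leq(2d\lambda)^r\leq u^r$. Take $U_1,\dots,U_b$ from Lemma \ref{lem:committees}. For $z\in\cZ=\cJ(W,d)$, define:
\[ \mu(z)=\{v\in[b]:|\dep(z)\cap U_v|\geq2r+5\}. \]
Lemma \ref{lem:committees}, applied to $E=\dep(z)\cap W$, gives $|\mu(z)|<d<2^r$. By the definition of $\mu$, $\cZ_v\subseteq\cJ(U_v,2r+4)$. Apply Proposition \ref{prop:marks} with $V=[b]$. It produces at most $3^rb\leq(6d\lambda)^r$ functions, each a sum of at most $2^{2^r\lambda}\leq2^{2d\lambda}$ products. \qed

\paragraph{Proof of Proposition \ref{prop:small}:} Write $F=\sum_{j\in J}T_j$ with $|J|\leq2^\lambda$, and take the colorings $\kappa_j$ from Lemma \ref{lem:colorings}. A factor $z$ of $T_j$ depends on at most $m-1$ players of $U$. Hence some color $a\in[m]$ is not taken by $\kappa_j$ on $\dep(z)\cap U$. Assign the factor to the least such color, and let $\phi_{j,a}$ be the product of the factors of $T_j$ assigned to $a$. Then $T_j=\prod_a\phi_{j,a}$, and $\phi_{j,a}$ is visible to every $v\in U$ with $\kappa_j(v)=a$.

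By Lemma \ref{lem:newton}, applied at each $x$, $d!\,F$ is an integer polynomial in the $2^m-1$ functions $D_A$. By Lemma \ref{lem:colorings}, for each summand $\prod_{a\in A}\phi_{\iota(a),a}$ of $D_A$ there is a player $v\in U$ to whom all of its factors are visible. Assign the summand to the least such player, and let $D_{A,v}$ be the sum of the summands assigned to $v$. Then $D_A=\sum_{v\in U}D_{A,v}$, and $D_{A,v}$ is visible to $v$. There are at most $2^m|U|$ functions $D_{A,v}$. \qed

\subsection{Proofs for Section \ref{sec:protocol}}

\paragraph{Proof of Theorem \ref{th:main}:} Let $d_0=d$ and $\lambda_0=\lambda$. For $i=0,1$, define:
\[ r_i=\lfloor\log d_i\rfloor+1,\qquad d_{i+1}=2r_i+4,\qquad\lambda_{i+1}=2d_i\lambda_i. \]
Let $m=d_2+1$ and $u=2m^{m+1}\lambda_2=8m^{m+1}d_1d\lambda$. Since $d_1\leq2\log d+6$ and $m\leq2\log d_1+7$, we have $m^{m+1}d_1=O(d^{1/4})$. Hence $u^4=O(d^5\lambda^4)$. For $C$ large enough, there is a set $W$ of $u^4$ players. The other players send nothing.

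First, $F\in\Sigma_{2^\lambda}(\cJ(W,d))$ and $u^2\geq\max(d^2,2d\lambda)$. Apply Proposition \ref{prop:large} with $u^2$ in place of $u$. It expresses $F$ as an integer polynomial in at most $(6d\lambda)^{r_0}$ functions, each in $\Sigma_{2^{\lambda_1}}(\cJ(W',d_1))$ for some set $W'$ of $u^2$ players.

Second, $u\geq\lambda_2=2d_1\lambda_1$. Also $u\geq8d_1d\geq d_1^2$, because $d_1\leq8d$. So Proposition \ref{prop:large} applies to each of these functions, with parameters $(d_1,\lambda_1,u)$. As a result, $F=\Phi(G_1,\dots,G_M)$ for an integer polynomial $\Phi$, where:
\[ M\leq(6d\lambda)^{r_0}(6d_1\lambda_1)^{r_1}, \]
and each $G_i$ belongs to $\Sigma_{2^{\lambda_2}}(\cJ(U,d_2))$ for some set $U$ of $u$ players.

Third, Proposition \ref{prop:small} applies to each $G_i$, by the choice of $u$. It expresses $d_2!\,G_i$ as an integer polynomial in at most $2^mu$ functions, each visible to some player.

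For each of these functions, one player to whom it is visible sends its value modulo $d_2!\,N$. The referee computes $d_2!\,G_i(x)$ modulo $d_2!\,N$, which determines $G_i(x)$ modulo $N$. Evaluating $\Phi$ then gives $F(x)$ modulo $N$. All committees, colorings and polynomials are fixed independently of $x$, so the protocol is deterministic and simultaneous.

The cost is at most $M2^mu\lceil\log(d_2!\,N)\rceil$. Here $r_0$ and $r_1$ are $O(\log2d)$. Each of $6d_1\lambda_1$, $2^m$, $u$ and $d_2!$ is at most $(2d\lambda)^{O(1)}$. The cost is therefore at most $(2d\lambda)^{O(\log2d)}\log N$. \qed

\subsection{Proofs for Section \ref{sec:circuits}}

\paragraph{Proof of Theorem \ref{th:circuits}:} Apply (\ref{eq:BT}) to each circuit, and write $C_i=h_i(y_i)$ for $i=0,\dots,t$. On Boolean inputs, each $y_i$ takes values in $[-2^D,2^D]$. By Bertrand's postulate, there is a prime $\ell$ with $2^{D+2}<\ell<2^{D+3}$. An integer in $[-2^D,2^D]$ is determined by its residue modulo $\ell-1$, and also by its residue modulo $\ell$.

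Take $i\geq1$. Each monomial of $y_i$ involves at most $D$ input bits, so it is a $D$-junta under any partition of the inputs. Moreover, $C_i(x)$ is a function of $y_i(x)\bmod(\ell-1)$. By Lemma \ref{lem:exp} with $R=\ell-1$, $C_i$ is congruent modulo $\ell$ to some $F_i\in\Sigma_{\ell-1}(\cJ([k],D))$.

Let $F=y_0(F_1,\dots,F_t)$. The polynomial $y_0$ has at most $2^D$ monomials, each of degree at most $D$. Expand each of them, and treat its coefficient as a constant factor. This writes $F$ as a sum of at most $2^D(\ell-1)^D\leq2^{D(D+4)}$ products of $D$-juntas. Hence Assumption \ref{ass:local} holds with $d=D$ and $\lambda=D(D+4)$.

By Theorem \ref{th:main} with $N=\ell$, $O(D^{13})$ players compute $F\bmod\ell$ at cost $2^{O(\log^2(2D))}$. This residue equals $y_0(C_1(x),\dots,C_t(x))\bmod\ell$. It determines the value of $y_0$, and the referee applies $h_0$ to obtain $f(x)$. The stated bounds follow from $D=\lceil(\log S)^c\rceil$. \qed

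\subsection{Proofs for Section \ref{sec:fields}}

\paragraph{Proof of Theorem \ref{th:fields}:} Write $\xi=x_1+\dots+x_k$ and $\F_q=\F_p[T]/(g)$, where $g$ is irreducible of degree $n$. Let $w$ be the least integer such that $Q=p^w\geq pn^2$, and let $K$ be the field of order $Q$. Then $w\leq2+2\log n$ and $\log Q=O(\log(pn))$. The proof has four steps.

\medskip\noindent\underline{Step 1}) \textit{Products in the small field $K$.} For $e\geq1$, the map $\xi\mapsto\xi^e$ depends only on $e$ modulo $q-1$, so assume $1\leq e\leq q-1$. The base-$p$ expansion of $e$ gives $e=\sum_{l=1}^Ep^{i_l}$, with $E\leq(p-1)n<Q$. Let $A_l(\xi)\in\F_p[T]$ be the representative of $\xi^{p^{i_l}}$ of degree less than $n$. Each map $A_l$ is $\F_p$-linear. The polynomial $\Pi=\prod_lA_l(\xi)$ has degree less than $pn^2\leq Q$, and it represents $\xi^e$.

On polynomials over $\F_p$ of degree less than $Q$, evaluation at all points of $K$ is $\F_p$-linear and injective. The linear functional which reduces such a polynomial modulo $g$ and applies $\tau$ therefore factors through evaluation. Hence there are $\F_p$-linear maps $\tau_\alpha:K\to\F_p$, not depending on $x$, such that:
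\begin{equation}\label{eq:interpolation}
\tau(\xi^e)=\sum_{\alpha\in K}\tau_\alpha\big(\Pi(\alpha)\big),\qquad\Pi(\alpha)=\prod_{l=1}^Ea_{\alpha,l}(x),\qquad a_{\alpha,l}(x)=\sum_{v=1}^kA_l(x_v)(\alpha).
\end{equation}

\medskip\noindent\underline{Step 2}) \textit{Discrete logarithms.} Let $\gamma$ generate $K^\times$. Define $\nu(\gamma^i)=i$ for $0\leq i\leq Q-2$, and $\nu(0)=Q^2$. Let $\sigma_\alpha(x)=\sum_l\nu(a_{\alpha,l}(x))$. Since $E<Q$, we have $0\leq\sigma_\alpha<Q^3$. If some $a_{\alpha,l}$ is zero, then $\sigma_\alpha\geq Q^2$ and $\Pi(\alpha)=0$. Otherwise, $\sigma_\alpha<Q^2$ and $\Pi(\alpha)=\gamma^{\sigma_\alpha}$. So $\sigma_\alpha\bmod Q^3$ determines $\Pi(\alpha)$. It follows that there are maps $h_\alpha:\Z/Q^3\Z\to\{0,\dots,p-1\}$ such that $h_\alpha(\sigma_\alpha\bmod Q^3)$ represents $\tau_\alpha(\Pi(\alpha))$. Define the integer:
\[ H(x)=\sum_{\alpha\in K}h_\alpha\big(\sigma_\alpha(x)\bmod Q^3\big). \]
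Then $0\leq H<pQ$ and, by (\ref{eq:interpolation}), $H\bmod p=\tau(\xi^e)$.

\medskip\noindent\underline{Step 3}) \textit{Modulo $Q^3$, $\sigma_\alpha$ is a sum of juntas.} Fix a basis of $K$ over $\F_p$. For $b\in K$ and $i\in[w]$, let $\langle b\rangle_i\in\{0,\dots,p-1\}$ be the $i$-th coordinate of $b$. Define the integer-valued function:
\[ I_{\alpha,l,b}(x)=\prod_{i=1}^w\bigg(1-\Big(\sum_{v=1}^k\big\langle A_l(x_v)(\alpha)\big\rangle_i-\langle b\rangle_i\Big)^{p-1}\bigg). \]
By Fermat's little theorem, it is congruent modulo $p$ to $1$ if $a_{\alpha,l}(x)=b$, and to $0$ otherwise. Let $t=3w$, so that $p^t=Q^3$, and consider the polynomial of degree $2t-1$:
\[ M_t(Y)=Y^t\sum_{i=0}^{t-1}\binom{t-1+i}{i}(1-Y)^i. \]
It is divisible by $Y^t$. The sum consists of the first $t$ terms of the expansion of $Y^{-t}$ in powers of $1-Y$, so $M_t(Y)-1$ is divisible by $(1-Y)^t$ in $\Z[Y]$. Hence, if an integer $y$ is congruent to $\varepsilon\in\{0,1\}$ modulo $p$, then $M_t(y)\equiv\varepsilon$ modulo $p^t$. This implies:
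\[ y_\alpha(x):=\sum_{l=1}^E\sum_{b\in K}\nu(b)\,M_t\big(I_{\alpha,l,b}(x)\big)\equiv\sigma_\alpha(x)\pmod{Q^3}. \]
The function $y_\alpha$ is an integer polynomial of degree at most $(2t-1)w(p-1)$ in the functions $\langle A_l(x_v)(\alpha)\rangle_i$. Each of these depends on at most one forehead. So $y_\alpha$ is a sum of integer-valued $d$-juntas, with $d=6pw^2$.

\medskip\noindent\underline{Step 4}) \textit{The protocol.} By the theorem of \citet{Linnik44}, the least prime congruent to $1$ modulo an integer $R\geq2$ is at most $R^{O(1)}$. Let $\ell$ be this prime for $R=Q^3$. Then $\ell>Q^3>pQ$, so $H\bmod\ell$ determines $H$. By Step 3 and Lemma \ref{lem:exp}, each of the $Q$ summands of $H$ is congruent modulo $\ell$ to a member of $\Sigma_{Q^3}(\cJ([k],d))$. Hence $H$ is congruent modulo $\ell$ to a function that satisfies Assumption \ref{ass:local} with:
\[ d=6pw^2=O(p\log^2n),\qquad\lambda=\lceil4\log Q\rceil=O(\log(pn)). \]
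Apply Theorem \ref{th:main} with $N=\ell$. It requires $O(d^5\lambda^4)=O(p^5\log^{14}(pn))$ players. Since $2d\lambda$ and $\log\ell$ are at most $(p\log n)^{O(1)}$, the cost is $2^{O(\log^2(p\log n))}$. The referee recovers $H$ and outputs $H\bmod p$.

Finally, let $p$ be odd. Take $e=(q-1)/2$ and any linear $\tau$ with $\tau(1)=1$. By Euler's criterion, $\tau(\xi^e)=\chi(\xi)$ in $\F_p$. The values $0$, $1$ and $-1$ are distinct in $\F_p$, so this determines $\chi(\xi)$. \qed

\end{document}
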